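\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
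\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bk}{\mathbf{k}}

\title[Level lines of the GFF with arbitrary boundary heights]{Connection probabilities for level lines of the Gaussian free field with arbitrary boundary heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the joint law of the connections made by the level lines of the Gaussian free field at all odd multiples of $\lambda$, for arbitrary real piecewise constant Dirichlet data on a simply connected domain. Karrila, Peltola and Schoug found this law when all boundary heights are multiples of the height gap $2\lambda$. For other heights, the lines touch the boundary and the number of connections is random. We prove that the probabilities are the coefficients of an explicit Fredholm determinant in a basis of $\SL_2$ invariants indexed by planar link patterns.

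This also gives the crossing probabilities of first passage sets for all such data. For a quadrilateral with four arbitrary heights of alternating signs, they are sums of Fourier coefficients of a single function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Although the planar Gaussian free field (GFF) is only a distribution, it has level lines. They are curves of $\SLE_4$ type, across which the field jumps by $2\lambda$, where $\lambda=\sqrt{\pi/8}$ \cite{Dub09,SS13,WW17}. When the boundary data has several jumps, these curves can connect the boundary in several ways, and one asks for the probability of each.

The answer is known when the boundary heights lie in the lattice $2\lambda\bZ$. Peltola and Wu \cite{PW19} solved the case of alternating jumps of size $2\lambda$. Liu and Wu \cite{LW21} treated all sequences of such jumps. They also computed the crossing probability of the first passage set in a rectangle with alternating heights $\pm\mu$, a model studied in \cite{DWW20}, at the single value $\mu=2\lambda$. The main theorem of Karrila, Peltola and Schoug \cite{KPS26} allows all jumps in $2\lambda\bZ$, and expresses the probabilities through degenerate conformal blocks with $c=1$. The subsequent formula in an annulus \cite{HLW26} again concerns lattice heights. The lattice condition keeps the lines away from the boundary. In a simply connected domain it also places their partition functions in a finite-dimensional space.

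In this article we remove the lattice condition. For every real piecewise constant boundary condition, we obtain
\begin{itemize}[leftmargin=*]
\item the joint law of the connections of the level lines of all heights in $(2\bZ+1)\lambda$ (Theorem~\ref{thm:main});
\item the connection probabilities of the first passage sets (Proposition~\ref{prop:frontier}), with a simpler formula for quadrilaterals that covers all $\mu>0$ (Theorem~\ref{thm:quad}); and
\item the continuity of these laws under weak convergence of the data (Theorem~\ref{thm:stable}).
\end{itemize}

\subsection{Connection probabilities and a Fredholm determinant}\label{subsec:intro_main}

By conformal invariance, we work in the unit disc $\bD$, with boundary $\bT$ oriented counterclockwise. Let $\beta\colon\bT\to\bR$ be piecewise constant, with jumps $d_j=\beta(x_j^+)-\beta(x_j^-)$ at $x_1,\dots,x_p$. Let $\PR_\beta$ be the law of the GFF with boundary data $2\lambda\beta$. From now on, heights are measured in units of $2\lambda$. For $m\in\bZ$, an \emph{$m$-line} is a level line with boundary values $m$ and $m+1$ on its two sides.

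Complete the graph of $\beta$ by vertical segments to a closed curve in $\bT\times\bR$. A \emph{site} of \emph{level} $m$ is a connected component of the intersection of this curve with $\bT\times(m,m+1)$. We number all the sites $1,\dots,n$ cyclically along the curve, and assume $n\ge2$, since otherwise there is nothing to connect. Site $i$ has level $m_i$. It is entered at a height $h_{i-1}$ and left at a height $h_i$, both in $\{m_i,m_i+1\}$, and we put $q_i=h_i-h_{i-1}$. Its \emph{support} $I_i$ is the closure of its projection to $\bT$. We speak of an \emph{interval site} or a \emph{point site} according to the form of $I_i$. Sites of equal level have disjoint supports.

Between the sites $i$ and $i+1$, the curve may stay at height $h_i$ along an arc, called a \emph{plateau}. Otherwise it passes through $h_i$ during a jump, and we call $(i,i+1)$ a \emph{rising} or \emph{falling junction}, according to the sign of the jump.

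An $m$-line touches $\bT$ only on the supports of level $m$. Those excursions from $\bT$ of the $m$-lines, $m\in\bZ$, which join two different sites are called \emph{crossings}; the precise definition is in Section~\ref{subsec:crossings}. There are finitely many crossings, and we let $\vartheta$ be the multiset of the pairs of sites that they join.

A \emph{pattern} is a multiset $\alpha$ of $|\alpha|$ non-crossing links $\{i,j\}$, $i\ne j$, in which the valence of each $i$ has the parity of $q_i$. Draw the links disjointly. Mark their ends at site $i$, in counterclockwise order, by the steps $\uparrow,\downarrow$ of the path from $h_{i-1}$ to $h_i$ which alternates between $m_i$ and $m_i+1$. The pattern is \emph{admissible} if every link joins an $\uparrow$ to a $\downarrow$. We then orient the links from $\uparrow$ to $\downarrow$.

Write $[v,v']=\det(v,v')$ for $v,v'\in\bC^2$. Let $\sV$ be the set of families of vectors $(f_i,g_i)_{i\le n}$ such that $[f_i,g_i]=1$ for all $i$, and
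\begin{equation}\label{eq:junction}
[f_i,f_{i+1}]=0\ \text{ at rising junctions},\qquad [g_i,g_{i+1}]=0\ \text{ at falling junctions}.
\end{equation}
Given a pattern $\alpha$, put $f_i$ on each end $\uparrow$ and $g_i$ on each end $\downarrow$ at site $i$. Let $\Delta_\alpha$ be the product over the links of the bracket of their two vectors. The vector $f$ is written first if the marks differ, and the smaller index first otherwise. For admissible $\alpha$, we thus have
\[
\Delta_\alpha=\prod_{(i\to j)\in\alpha}W_{ij},\qquad\text{where } W_{ij}=[f_i,g_j].
\]

The boundary data enters through the functions
\begin{equation}\label{eq:FG}
F(z)=\exp\oint_\bT\frac{\beta(\zeta)\,\ud\zeta}{z-\zeta},\qquad G(w,z)=\frac{F(w)/F(z)-1}{z-w},\qquad z,w\notin\bT .
\end{equation}
On each side of $\bT$, the function $F$ is a constant multiple of a branch of $\prod_j(z-x_j)^{d_j}$. In Definition~\ref{def:tau} we set
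\[
\tau_\beta(W)=(\text{an elementary factor})\times\det(1+GL),
\]
where $L$ is an explicit kernel of Cauchy type. When there are no junctions, the factor is $1$, the operators act on loops around the supports, and $L(z,w)=(W_{ij}-1)/(w-z)$ for $z$ on the $i$th loop and $w$ on the $j$th.

The function $\tau_\beta$ has an expansion $\sum_\bk\hat\tau_\beta(\bk)W^\bk$ in monomials in the entries of $W$. On $\sV$, the Pl\"ucker relation rewrites each monomial as a finite sum $W^\bk=\sum_\alpha c_\alpha(\bk)\Delta_\alpha$, with purely combinatorial integer coefficients (Section~\ref{subsec:comb}).

\begin{maintheorem}\label{thm:main}
Let $\beta$ be any real piecewise constant boundary data. Then $\vartheta$ is almost surely an admissible pattern, and the probability of an admissible $\alpha$ is the coefficient of $\Delta_\alpha$ in $\tau_\beta$:
\begin{equation}\label{eq:main}
\PR_\beta[\vartheta=\alpha]=\sum_\bk c_\alpha(\bk)\,\hat\tau_\beta(\bk).
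\end{equation}
The series converges absolutely, and $\PR_\beta[|\vartheta|\ge l]\le Ce^{-cl^2}$ for constants $c,C>0$ depending on $\beta$. If $0\le\beta\le1$, then for every matrix $W$ with unit diagonal and rank at most two,
\begin{equation}\label{eq:genfun}
\EX_\beta\Big[\prod_{(i\to j)\in\vartheta}W_{ij}\Big]=\tau_\beta(W).
\end{equation}
\end{maintheorem}

The setting of \cite{KPS26} is that of integer-valued $\beta$. All sites are then point sites, and $\vartheta$ is the unfused form of the link pattern studied there. The kernel $G$ has finite rank, and \eqref{eq:main} is a finite formula for their ratio $\sZ_\alpha/\sU_\beta$.

\subsection{First passage sets and quadrilaterals}

The first passage set (FPS) of level $m$ consists, informally, of the points joined to the boundary by a path on which the field is at least $m$ \cite{ALS20a}. It is the scaling limit of the corresponding set for the metric graph GFF \cite{ALS20b}. Its frontier pairs the points where $\beta$ rises above $m$ with the points where $\beta$ returns to $(-\infty,m]$. By Proposition~\ref{prop:frontier}, these pairings are explicit functions of $\vartheta$. Theorem~\ref{thm:main} therefore gives their joint law for all $m\in\bZ$.

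For a quadrilateral the combinatorics disappears. Let $\beta$ equal $a_1,-a_2,a_3,-a_4$ on the arcs $(x_1,x_2),\dots,(x_4,x_1)$, with all $a_j>0$. Let $\sC_+$ be the event that the FPS of level $0$ connects the two positive sides, that is, its frontier joins $x_1$ to $x_4$. Let $\sC_-$ be the corresponding event for the negative sides and the negated field. For an arc $I$, put
\[
\Omega(I)=\{rx: x\in I,\ 1/2\le r\le2\}.
\]
Let $\Gamma$ consist of the positively oriented boundaries of $\Omega([x_4,x_2])$ and $\Omega([x_2,x_4])$, and $\Gamma'$ of those of $\Omega([x_1,x_3])$ and $\Omega([x_3,x_1])$. Each of the first two sectors overlaps each of the last two over one side of the quadrilateral. On their product, take the branch of $(z/w)^s$ that equals $1$ on the diagonal. With the determinant as in \eqref{eq:fredholm}, define
\[
T(s)=\exp\Big(\ii s\int_0^{2\pi}\beta(e^{\ii t})\,\ud t\Big)\det(1+GL_s),\qquad L_s(z,w)=\frac{(z/w)^s-1}{w-z},\quad z\in\Gamma,\ w\in\Gamma'.
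\]

\begin{maintheorem}\label{thm:quad}
For all $a_1,a_2,a_3,a_4>0$, the function $T$ is entire and has period $1$. Its Fourier coefficients $\hat T(l)=\int_0^1T(s)e^{-2\pi\ii ls}\,\ud s$ satisfy
\[
\PR_\beta[\sC_+]=\sum_{l\ge1}\hat T(l),\qquad \PR_\beta[\sC_-]=\sum_{l\le-1}\hat T(l),\qquad \PR_\beta[\textnormal{neither}]=\int_0^1T(s)\,\ud s .
\]
\end{maintheorem}

When all $a_j=1$, only $|l|\le1$ contributes. Cauchy's determinant formula then gives $\hat T(1)=q^4$, with $q=\frac{|x_1-x_2||x_3-x_4|}{|x_1-x_3||x_2-x_4|}$, which is the value found in \cite{LW21}.

\subsection{Discussion}

The proof replaces a height in $(m,m+1)$ by data that alternates rapidly between $m$ and $m+1$ and has the same average. For such data the probabilities are known \cite{PW19,LW21}. We collect them into a ratio of Cauchy-type determinants, which has a limit as the number of jumps grows. It then remains to show that the law of the connections is unchanged in this limit.

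Several ideas are borrowed. The use of $\SL_2$-valued weights to read off the topology of a curve ensemble comes from work on double dimers and $\mathrm{CLE}_4$ by Kenyon \cite{Ken14}, Dub\'edat \cite{Dub19}, and Basok and Chelkak \cite{BC21}. Lemma~\ref{lem:cauchy} repackages the formulas of \cite{KW11,PW19} in this spirit. The separation of lines with a common starting point by growing short initial segments is taken from \cite{KPS26}. Lupu and Wu \cite{LuWu21} proved a weak continuity result for a single level line, by a different method. Similar Fredholm determinants represent isomonodromic tau functions \cite{GL18}. We expect $\tau_\beta$ to be such a function, up to normalization, but we neither prove nor use this. We also do not address the conjecture of \cite{KPS26} on multiple $\SLE_\kappa$.

\medskip
\noindent\textbf{Organization of this article.}
Section~\ref{sec:prelim} contains the combinatorics and the definition of the crossings. Section~\ref{sec:det} defines $\tau_\beta$ and obtains it as a limit from integer-valued data. Section~\ref{sec:hom} proves the continuity of the law of $\vartheta$ and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:quad}.

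\section{Preliminaries}\label{sec:prelim}

Throughout, $c,C>0$ are constants that depend only on $\beta$.

\subsection{Combinatorial notation}\label{subsec:comb}

A pattern is \emph{reduced} if no link joins the two sites of a junction. At a rising junction $(i,i+1)$, the last end at $i$ and the first end at $i+1$ are both marked $\uparrow$. At a falling junction both are marked $\downarrow$. If $i$ and $i+1$ are linked, then these two ends are linked to each other. Hence admissible patterns are reduced, and $\Delta_\alpha=0$ on $\sV$ if $\alpha$ is not reduced.

A product of brackets of the vectors $f_i,g_i$ has \emph{weight} $q=(q_i)$ if, for each $i$, the number of occurrences of $f_i$ minus that of $g_i$ is $q_i$. We use two classical facts \cite{KR84}. The $\SL_2$-invariant polynomials of vectors $u_1,\dots,u_n\in\bC^2$ are generated by the brackets. Moreover, the products $\prod_{\{i<j\}\in\alpha}[u_i,u_j]$ over non-crossing multisets $\alpha$ form a basis of them.

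\begin{lemma}\label{lem:straight}
The functions $\Delta_\alpha$, with $\alpha$ reduced, are linearly independent on $\sV$. On $\sV$, every product of $k$ brackets of weight $q$ equals a sum $\sum_\alpha c_\alpha\Delta_\alpha$ over reduced patterns with $|\alpha|\le k$, where $c_\alpha\in\bZ$ and $\sum_\alpha|c_\alpha|\le(k+2)^{Ck}$.
\end{lemma}

\begin{proof}
We first work on $\SL_2^n$, that is, without the equations \eqref{eq:junction}. Brackets within one site equal $0$ or $\pm1$. Draw the others as chords of a regular $n$-gon. If two chords cross, the Pl\"ucker relation writes the product as a sum of two products of smaller total chord length.

If no chords cross, they form a pattern $\alpha$. By the weight condition, the product differs from $\pm\Delta_\alpha$ only in the order of the letters $f_i,g_i$ at each site. The order can be corrected by at most $k$ exchanges, using
\[
[f_i,X][g_i,Y]-[g_i,X][f_i,Y]=[X,Y].
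\]
Each exchange creates one extra product, which is shorter by the strict triangle inequality. All these operations preserve the weight and do not increase the number of brackets. Each new product is shorter by at least $c$, so the recursion has depth at most $Ck$. We obtain at most $(k+2)^{Ck}$ terms $\pm\Delta_\alpha$. Restricting to $\sV$ proves the second claim.

The $\Delta_\alpha$, over all patterns, are independent on $\SL_2^n$. To see this, take $f_i=tu_i$ and $g_i=tu_i+t^{-1}u_i'$ with $[u_i,u_i']=1$. As $t\to\infty$, the leading term of $\Delta_\alpha$ is $\pm t^{2|\alpha|}\prod_{\{i<j\}\in\alpha}[u_i,u_j]$, and these terms are independent.

Now suppose that a combination $P$ of reduced $\Delta_\alpha$ vanishes on $\sV$. Let $b_e$ be the bracket in \eqref{eq:junction} for the junction $e$. The directions of the $2n$ vectors are independent local coordinates on $\SL_2^n$, and the equations $b_e=0$ identify pairs of them along a graph without cycles. So the $b_e$ have independent differentials on $\sV$, and they generate its ideal. Write $P=\sum_eb_eQ_e$. Averaging over $\mathrm{SU}(2)$ and over the scalings $(f_i,g_i)\mapsto(t_if_i,t_i^{-1}g_i)$ with $|t_i|=1$, we may assume that $b_eQ_e$ is a combination of bracket products of weight $q$ with the factor $b_e$.

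Apply the above procedure to such a product. The chord $b_e$ is a side of the polygon, so no chord crosses it. Order the parallel chords so that $b_e$ joins the last end at $i$ to the first end at $i+1$. Its letters are then correct, so it is never altered. Thus $P$ is also a combination of non-reduced $\Delta_\alpha$ on $\SL_2^n$, and all its coefficients vanish.
\end{proof}

The matrices $W_{ij}=[f_i,g_j]$ coming from $\sV$ belong to the set $\sW$ of complex $n\times n$ matrices with unit diagonal such that, for all $j$,
\begin{equation}\label{eq:W}
\begin{aligned}
W_{ij}&=W_{i,i+1}W_{i+1,j}&&\text{if $(i,i+1)$ is a rising junction},\\
W_{j,i+1}&=W_{ji}W_{i,i+1}&&\text{if $(i,i+1)$ is a falling junction}.
\end{aligned}
\end{equation}
In both cases $W_{i,i+1}W_{i+1,i}=1$. A \emph{rising cluster} is a maximal string of one or more consecutive sites connected by rising junctions. \emph{Falling clusters} are defined likewise.

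For a rising cluster $U$ and a falling cluster $V$, the relations \eqref{eq:W} say exactly that the block $U\times V$ of $W$ is determined by one of its entries and by the numbers $W_{i,i+1}$ at the junctions. If $U\cap V=\emptyset$, that entry is free. If $U$ and $V$ share one site, it is fixed by the unit diagonal. If they share two sites, then together they run around the whole cycle, there is no plateau, and the unit diagonal imposes the one further condition
\[
\chi\coloneqq W_{12}W_{23}\cdots W_{n1}=1 .
\]
As coordinates on $\sW$ we take the free entries and the numbers $W_{i,i+1}$ at the junctions, omitting one of the latter in the last case. This identifies $\sW$ with some $\bC^a\times(\bC\setminus\{0\})^b$.

A holomorphic function $\tau$ on $\sW$ therefore has a Laurent expansion $\sum_\bk\hat\tau(\bk)W^\bk$, with $\bk\in\bZ_{\ge0}^a\times\bZ^b$. The monomial $W^\bk$ is a product of $|\bk|=\sum_e|k_e|$ entries of $W$. If it has weight $q$, we let $c_\alpha(\bk)$ be its coefficients in Lemma~\ref{lem:straight}. Otherwise we put $c_\alpha(\bk)=0$; such monomials will not occur in $\tau_\beta$.

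\subsection{Level lines of the GFF}\label{subsec:lines}

Let $\Psi$ be a GFF with piecewise constant data $\beta$ in a simply connected domain with locally connected boundary. A \emph{forward} $m$-line has the value $m$ on its left and $m+1$ on its right. It can start from any boundary point $x$ with $\beta(x^-)<m+1$ and $\beta(x^+)>m$, and be aimed at any other boundary point. A \emph{backward} $m$-line is a forward $m$-line of $2m+1-\Psi$. Forward lines have the following standard properties, almost surely.

\begin{enumerate}[label=\textup{(L\arabic*)},leftmargin=*]
\item\label{L1} The line is an $\SLE_4(\underline\rho)$ determined by $\Psi$. It is a simple curve, continuous up to and including its terminal time. Unless it reaches its target, it terminates on first hitting a point $y$ on its right with $\beta(y^+)\le m$, or on its left with $\beta(y^-)\ge m+1$. Given the line up to a stopping time, the field in the complement is a GFF with the above boundary values \cite[Theorems~1.1.1--1.1.3]{WW17}.
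\item\label{L2} After time zero, it hits only boundary points $y$ with $\beta(y^-)>m$ and $\beta(y^+)<m+1$; see \cite[Section~2]{WW17} and \cite[Section~3]{ALS20a}.
\item\label{L3} It does not visit a given boundary point, except as its initial or terminal point. If $\beta(x^+)\in(m,m+1)$, it touches the boundary at arbitrarily small positive times \cite[Section~2]{WW17}.
\item\label{L4} If $A$ is a bounded-type thin local set determined by $\Psi$, such as a finite union of stopped level lines, then the line does not enter a component of the complement of $A$ whose boundary data is a constant integer \cite[Lemma~2.7]{AS18}.
\item\label{L5} Until it hits a closed set $K$, the line is a function of the restriction of $\Psi$ to a neighborhood of the closure of the complement of $K$. This function does not depend on the boundary data elsewhere \cite{ASW19}.
\end{enumerate}

Our only input on connection probabilities is the case of unit jumps. Let $\xi_1<\dots<\xi_{2N}$ be real. For the sequence $\epsilon\in\{\pm1\}^{2N}$ of steps of a Dyck path, put $\sU_\epsilon=\prod_{a<b}(\xi_b-\xi_a)^{\epsilon_a\epsilon_b/2}$. For a non-crossing perfect matching $\omega$ of $\{1,\dots,2N\}$, put $M_{\epsilon,\omega}=1$ if every link of $\omega$ joins opposite signs, and $M_{\epsilon,\omega}=0$ otherwise. The square matrix $M$ is invertible \cite{KW11}, \cite[Section~2]{KKP20}. Define $\sZ_\omega$ by $\sU_\epsilon=\sum_\omega M_{\epsilon,\omega}\sZ_\omega$.

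\begin{theorem}[{\cite[Theorems~1.4 and~1.5]{PW19}, \cite[Theorem~4.1]{LW21}}]\label{thm:unit}
For the GFF in $\bH$ whose data vanishes near $\infty$ and jumps by $\epsilon_a$ at $\xi_a$, the level lines form the matching $\omega$ with probability $M_{\epsilon,\omega}\sZ_\omega/\sU_\epsilon$.
\end{theorem}

\subsection{Crossings and the frontiers of first passage sets}\label{subsec:crossings}

An \emph{exploration} is a finite sequence of lines, each drawn for the conditional field in a component $O$ left by the earlier ones. A line starts at the first point of a site of $O$, say of level $m$. It is a forward $m$-line if this site is entered at height $m$, and a backward one otherwise. It is aimed at a point outside the supports of level $m$, and may be stopped at a stopping time. All choices depend only on what has been drawn.

Let $A$ be the union of the lines. By \ref{L2}, a line can meet an earlier one inside $\bD$ only at a tip of the same level and matching boundary values, where it terminates. So the components of $A\cap\bD$, called \emph{arcs}, form a locally finite family of disjoint simple curves, each with a level. Also by \ref{L2}, each site of a component of $\bD\setminus A$ is a tip, an original point site, or a nondegenerate piece of an original interval site.

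An end of an arc is thus a tip, or lies on an original site of the same level. An arc with both ends on one site encloses, together with that site, a closed region that we call a \emph{pocket}. An arc joining two different sites is a \emph{crossing}. A component is \emph{flat} if its boundary data is a constant integer. The exploration is \emph{complete} if every component outside the pockets is flat.

\begin{lemma}\label{lem:crossings}
Every exploration extends to a complete one. A complete exploration has finitely many crossings, and two complete explorations almost surely have the same crossings, with the same levels.
\end{lemma}

\begin{proof}
By continuity, all but finitely many excursions of a line have both ends on one site. So an exploration has finitely many crossings and finitely many components outside the pockets.

\emph{Extension.} In each of these components, first draw a very short line from the first point of every site. One side of this line becomes a plateau in front of the site, so no junction remains. We now use induction on the number of sites of a component without junctions.

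Take a site $I$ of level $m$, entered at height $m$, say. Run the line from its first point, aimed at the plateau following $I$, until it terminates. This happens at the last point of $I$, or at the first point of another site $I'$. The components cut off on the left carry no piece of $I$. Those cut off on the right carry only a piece of $I$. The component of the target has lost $I$ or $I'$. So if there were at least two sites, every new component has fewer. If $I$ was the only site, the line leaves only pockets and a flat component.

\emph{Uniqueness.} Let $A,A'$ be complete. Apply \ref{L4} to the lines of $A'$ in turn, conditioning on the earlier ones, as in the uniqueness proof for two-valued sets in \cite{ASW19}. This shows that $A'$ avoids the flat components of $A$. The crossings and maximal pockets of $A$ are disjoint and locally finite in $\bD$. Hence each arc of $A'$ lies in one of them.

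Suppose that a crossing lies in a pocket of a site $I$. Its ends lie on the support of $I$, and on two different sites of a common level. They must then be the two endpoints of that support, and so must the ends of the arc bounding the pocket. The part of this arc that was drawn first would be an excursion starting from an endpoint of the interval site $I$, which contradicts \ref{L3}.

So each crossing of $A'$ is a crossing of $A$, and conversely. The flat components on its two sides are the same for $A$ and $A'$. They have the same boundary values, namely those of the local set $A\cup A'$ \cite[Lemma~3.11]{SS13}.
\end{proof}

This defines $\vartheta$. The same argument shows that any excursion of any $m$-line between two different sites is one of the crossings. We may begin a complete exploration with the short lines above, which place the sites on disjoint boundary arcs in their cyclic order. Reading the values of the flat components along each site then shows that $\vartheta$ is an admissible pattern.

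Fix $m\in\bZ$. From each point $x$ with $\beta(x^-)\le m<\beta(x^+)$ in turn, run the forward $m$-line aimed at a point just before $x$ until it terminates. By \ref{L2}, each line removes one such point and creates none. In the end, the data of every component is either everywhere at most $m$ or everywhere greater than $m$. Adding the FPS of the components of the second kind gives the FPS of the whole field, by its uniqueness \cite[Theorem~4.3]{ALS20a}; compare \cite[Section~2.5]{KPS26}. These lines are therefore the \emph{frontier lines} of level $m$.

\begin{proposition}\label{prop:frontier}
The connections of the frontier lines of all levels are obtained from $\vartheta$ by the following rule. On starting from a site or arriving at it, move counterclockwise along the site to the next end of a link, and follow that link. If there is no further end, stop at the last point of the site.
\end{proposition}

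\begin{proof}
The frontier lines of level $m$ form an exploration. Extend it to a complete one. A frontier line hits the boundary in counterclockwise order, passes from site to site by crossings, and terminates at the last point of a site. The stretch of a site along which it runs is no longer part of a site of any component outside the pockets. So no other crossing ends on that stretch.
\end{proof}

\section{Fredholm determinants and integer-valued boundary data}\label{sec:det}

\subsection{Definition of the determinant}

Fix a small $\rho>0$. For each cluster, take the union $I$ of the supports of its sites. At each end of the cluster that borders a plateau, prolong $I$ by the angle $\rho$ if the cluster is rising, and by $2\rho$ if it is falling. Denote the sector $\Omega(I)$ by $\Omega_U$ for a rising cluster $U$, and by $\Omega'_V$ for a falling cluster $V$. Put
\[
\Gamma=\bigsqcup_U\partial\Omega_U,\qquad \Gamma'=\bigsqcup_V\partial\Omega'_V,
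\]
with positive orientation. A sector over a single point has a boundary traversed twice, and contributes nothing. The contour $\Gamma$ crosses $\bT$ only on plateaus and at falling junctions, and $\Gamma'$ only on plateaus and at rising junctions. They never cross $\bT$ at the same point.

Let $W\in\sW$. If there is a plateau, number the sites so that it lies between $n$ and $1$, and put $s=0$. Otherwise, choose $s$ with $e^{-2\pi\ii s}=\chi$ and $|\mathrm{Re}\,s|\le1/2$. Put $\kappa_1=1$. For $i<n$, put $\kappa_{i+1}=W_{i,i+1}\kappa_i$ if $(i,i+1)$ is a junction, and $\kappa_{i+1}=\kappa_i$ if not. Let $\theta_i(z)=\kappa_iz^s$, where $\arg z$ increases continuously from site $1$ to site $n$. Then $\theta_{i+1}=W_{i,i+1}\theta_i$ at every junction, including $(n,1)$. By \eqref{eq:W}, the functions
\[
\widetilde W(z,w)=W_{ij}\,\theta_i(z)/\theta_j(w),\qquad i\in U,\ j\in V,
\]
glue to one holomorphic function near $\Omega_U\times\Omega'_V$.

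The kernel
\[
L(z,w)=\frac{\widetilde W(z,w)-1}{w-z}
\]
is also holomorphic there. Indeed, the junctions at one point all have the same type. So any common point of the supports of $U$ and $V$ lies in the support of a site $i\in U\cap V$. If $s=0$, then $\widetilde W\equiv W_{ii}=1$ on this block. If $s\ne0$, then $\chi\ne1$, so $i$ is the only shared site, and $\widetilde W(z,w)=(z/w)^s$ over it.

\begin{definition}\label{def:tau}
With $G$ as in \eqref{eq:FG}, we define, for $W\in\sW$,
\begin{equation}\label{eq:tau}
\tau_\beta(W)=\prod_{i=1}^n\kappa_i^{-q_i}\;\exp\Big(\ii s\int_0^{2\pi}\big(\beta(e^{\ii t})-h_0\big)\ud t\Big)\,\det(1+GL),
\end{equation}
where
\begin{equation}\label{eq:fredholm}
\det(1+GL)=\sum_{l\ge0}\frac1{(l!)^2}\int_{\Gamma^l}\int_{(\Gamma')^l}\det_{a,b\le l}G(w_b,z_a)\,\det_{a,b\le l}L(z_a,w_b)\prod_{a=1}^l\frac{\ud w_a\,\ud z_a}{(2\pi\ii)^2}.
\end{equation}
\end{definition}

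The proof of Proposition~\ref{prop:limit} shows that $G$ is bounded on $\Gamma'\times\Gamma$. Thus \eqref{eq:fredholm} is the Fredholm determinant of a product of two Hilbert--Schmidt operators.

\subsection{Unit jumps and Cauchy determinants}

Consider integer-valued data whose $2N$ jumps all have size one. Let $X$ be the set of positions of the up-steps, and $Y$ that of the down-steps. Call a non-crossing matching of $X\cup Y$ \emph{compatible} if each link joins $X$ to $Y$. Attach a vector $v_\xi\in\bC^2$ to each $\xi\in X\cup Y$. Let $[\omega]$ be the product of the brackets along the links of $\omega$, with the points of $X$ written first when $\omega$ is compatible.

\begin{lemma}\label{lem:cauchy}
We have an expansion over non-crossing matchings,
\begin{equation}\label{eq:cauchy}
\det_{x\in X,\,y\in Y}\Big(\frac{[v_x,v_y]}{y-x}\Big)\Big/\det_{x\in X,\,y\in Y}\Big(\frac1{y-x}\Big)=\sum_\omega p_\omega\,[\omega],
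\end{equation}
in which $p_\omega$, for compatible $\omega$, is the probability that the level lines form $\omega$.
\end{lemma}

\begin{proof}
The left side, denoted $S(v)$, is M\"obius invariant. We may thus work in $\bH$, with the minimum of the data near $\infty$. After a shift, the jumps form a Dyck sequence $\epsilon^0$ at points $\xi_1<\dots<\xi_{2N}$. Since $S$ is a multilinear invariant, we can write $S=\sum_\omega z_\omega\prod[v_a,v_b]$, where each link of $\omega$ is written with $a$ odd and $b$ even.

Fix vectors $e_\pm$ with $[e_+,e_-]=1$. Evaluate at $v_a=e_{\epsilon_a}$ for a Dyck sequence $\epsilon$. With $\sigma(\epsilon)=\prod_{a\text{ odd}}\epsilon_a$, the expansion gives $S=\sigma(\epsilon)\sum_\omega M_{\epsilon,\omega}z_\omega$.

On the other hand, let $E=\{a:\epsilon_a\ne\epsilon^0_a\}$, which has $l$ up-steps and $l$ down-steps. The bracket in the numerator of \eqref{eq:cauchy} is $-1$ if both points are in $E$, is $1$ if neither is, and is $0$ otherwise. Cauchy's determinant formula gives
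\[
S=(-1)^l\prod_{a\in E,\;b\notin E}(\xi_b-\xi_a)^{-\epsilon^0_a\epsilon^0_b}.
\]
The overall sign here is checked by translating $E$ to infinity. The number of negative factors is $\sum_{a\in E}(a-1)-\binom{2l}2$, which has the parity of $l+\sum_{a\in E}a$. Hence $S=\sigma(\epsilon)\sigma(\epsilon^0)\,\sU_\epsilon/\sU_{\epsilon^0}$.

Inverting $M$ gives $z_\omega=\sigma(\epsilon^0)\sZ_\omega/\sU_{\epsilon^0}$. For compatible $\omega$, reorienting the links from $X$ to $Y$ produces the sign $\sigma(\epsilon^0)$. Theorem~\ref{thm:unit} completes the proof.
\end{proof}

\subsection{Passage to the limit}

\begin{definition}
A \emph{deformation} of $\beta$ is a piecewise constant function $\beta'$, together with disjoint closed arcs or points $I'_1,\dots,I'_n$ in counterclockwise order, such that $\beta'\in[m_i,m_i+1]$ on $I'_i$ and $\beta'=h_i$ on the gap between $I'_i$ and $I'_{i+1}$. It is a \emph{staircase} if it is integer-valued. Under $\PR_{\beta'}$, the pattern $\vartheta$ records the crossings between different arcs $I'_i$. Deformations $\beta^\nu$ \emph{converge} to $\beta$ if the endpoints of each $I_i^\nu$ converge to those of $I_i$, and $\beta^\nu\to\beta$ weakly-$*$ in $L^\infty(\bT)$.
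\end{definition}

This convergence is metrizable. A deformation has no junctions, and all jumps of a staircase have size one. Staircases converging to $\beta$ exist: open small gaps at the junctions, and alternate rapidly between $m_i$ and $m_i+1$ in the right proportions.

For a staircase $\beta^\nu$, let $i(\xi)$ be the index of the arc that contains the step $\xi$, and put
\[
\tau^\nu(W)=\det_{x\in X,\,y\in Y}\Big(\frac{W_{i(x)i(y)}}{y-x}\Big)\Big/\det_{x\in X,\,y\in Y}\Big(\frac1{y-x}\Big),\qquad W\in\sW .
\]
This is a Laurent polynomial on $\sW$, and all its monomials have weight $q$.

Apply Lemma~\ref{lem:cauchy} with $f_i$ at the up-steps and $g_i$ at the down-steps in $I^\nu_i$. These steps alternate. A link inside $I_i^\nu$ encloses an even number of them, so it joins opposite steps and contributes $[f_i,g_i]=1$. Deleting such links from $\omega$ leaves a pattern $\alpha$, and the remaining steps agree with its marks. Thus $[\omega]=\pm\Delta_\alpha$. Moreover, $\omega$ is compatible exactly when $\alpha$ is admissible, and then the sign is $+$. By the linear independence in Lemma~\ref{lem:straight},
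\begin{equation}\label{eq:stair}
\PR_{\beta^\nu}[\vartheta=\alpha]=\sum_\bk c_\alpha(\bk)\,\hat\tau^\nu(\bk)\qquad\text{for admissible }\alpha .
\end{equation}

\begin{proposition}\label{prop:limit}
Let $\beta^\nu\to\beta$ be staircases. Then $\tau^\nu\to\tau_\beta$ locally uniformly on $\sW$, and $|\hat\tau^\nu(\bk)|\le Ce^{-c|\bk|^2}$ for all large $\nu$. The right side of \eqref{eq:main} defines a probability measure $\pi$ on admissible patterns, with $\pi[|\alpha|\ge l]\le Ce^{-cl^2}$. The law of $\vartheta$ under $\PR_{\beta^\nu}$ converges to $\pi$ in total variation.
\end{proposition}

\begin{proof}
\emph{Step 1: $\tau^\nu$ as a Fredholm determinant.} Move each radial side of a sector that passes through a junction $(i,i+1)$ so that it passes through the gap between $I_i^\nu$ and $I^\nu_{i+1}$. The resulting contours $\Gamma_\nu,\Gamma'_\nu$ converge to $\Gamma,\Gamma'$. A step in $I^\nu_i$ lies inside the sectors of the two clusters containing $i$, and in no other.

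Define $F_\nu,G_\nu$ by \eqref{eq:FG} for $\beta^\nu$. Then $F_\nu(z)=\prod_{x\in X}(z-x)/\prod_{y\in Y}(z-y)$, so partial fractions give
\[
G_\nu(w,z)=\sum_{x\in X,\,y\in Y}\frac{B_{yx}}{(w-y)(z-x)}
\]
for some matrix $B$. For $x'\in X$ we have $G_\nu(x',z)=-1/(z-x')$. This says that $B$ is the inverse of the Cauchy matrix $(1/(y-x))$. By the residue theorem,
\[
\det(1+G_\nu L)=\det\big(1+B\,(L(x,y))_{x,y}\big)=\det\Big(\frac{\widetilde W(x,y)}{y-x}\Big)\Big/\det\Big(\frac1{y-x}\Big).
\]
The right side equals $\tau^\nu(W)$ times
\[
\frac{\prod_{x\in X}\theta_{i(x)}(x)}{\prod_{y\in Y}\theta_{i(y)}(y)}=\prod_i\kappa_i^{q_i}\exp\Big(-\ii s\int_0^{2\pi}\big(\beta^\nu(e^{\ii t})-h_0\big)\ud t\Big),
\]
where we summed by parts. So $\tau^\nu$ is given by \eqref{eq:tau}, with $\beta^\nu$ in place of $\beta$ and with the moved contours.

\emph{Step 2: bounds on $G_\nu$.} Weak convergence gives $F_\nu\to F$ locally uniformly off $\bT$. Consider a radial side through $\zeta\in\bT$, where $\beta^\nu(\zeta)=h$. We have
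\[
\log|F_\nu(r\zeta)|=-\int_{-\pi}^\pi\big(\beta^\nu(\zeta e^{\ii t})-h\big)\frac{r\sin t}{|r-e^{\ii t}|^2}\,\ud t .
\]
In a neighborhood of $t=0$ independent of $\nu$, the integrand vanishes on a plateau. It is nonnegative at a rising junction and nonpositive at a falling junction. Hence $|F_\nu|\le C$ on $\Gamma'_\nu$, and $|1/F_\nu|\le C$ on $\Gamma_\nu$.

Points of $\Gamma_\nu$ and $\Gamma'_\nu$ can be close to each other only away from $\bT$, where $F_\nu$ converges with its derivative. So $|G_\nu|\le C$ on $\Gamma'_\nu\times\Gamma_\nu$. After we parametrize the contours by fixed intervals, both kernels converge boundedly almost everywhere, hence in Hilbert--Schmidt norm. Their product converges in trace norm, and $\tau^\nu(W)\to\tau_\beta(W)$.

\emph{Step 3: growth in $W$.} Let $R=2+\max_{i,j}|W_{ij}|$. Then $|\kappa_i|^{\pm1}\le R^n$ and $|s|\le C\log R$. So the prefactor in \eqref{eq:tau} is at most $R^C$, and $|L|\le R^C$ on fixed neighborhoods of the products of sectors. Cover $\Gamma_\nu$ by a bounded number of small discs, and truncate the Taylor series of $L(\cdot,w)$ on each. This shows that the $j$th singular value of $L$ is at most $R^Ce^{-cj}$. Consequently,
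\[
|\tau^\nu(W)|\le R^C\prod_{j\ge1}(1+R^Ce^{-cj})\le\exp(C\log^2R).
\]
By Vitali's theorem, the convergence is locally uniform. Cauchy's estimates, on tori where the coordinates have modulus $r^{\pm1}$ with $r\ge2$, give $|\hat\tau^\nu(\bk)|\le r^{-|\bk|}\exp(C\log^2r)$. Optimizing in $r$ gives $|\hat\tau^\nu(\bk)|\le Ce^{-c|\bk|^2}$.

Finally, Lemma~\ref{lem:straight} gives $\sum_\alpha|c_\alpha(\bk)|\le(|\bk|+2)^{C|\bk|}$, and $c_\alpha(\bk)=0$ for $|\alpha|>|\bk|$. The remaining claims follow from \eqref{eq:stair} by dominated convergence over the pairs $(\alpha,\bk)$.
\end{proof}

\section{Connection probabilities for arbitrary heights}\label{sec:hom}

It remains to identify $\pi$ with the law of $\vartheta$ under $\PR_\beta$. We change the data on one site at a time, and explore only from the other sites. The difficulty is that two lines which approach the changed site might join each other instead of landing on it. The following formula controls this event.

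\subsection{Two neighboring jumps}

The formula is a case of the known probability that two parts of the boundary are not connected; compare \cite{LuWe18,ALS20b}. We include a short proof.

\begin{lemma}\label{lem:two}
Let $\beta\colon\bR\to[0,1]$ be piecewise constant with compact support. Suppose that $\beta=1$ on $(x,y)$, and $\beta(x^-)=\beta(y^+)=0$. For the GFF in $\bH$, the probability that a crossing joins $x$ to $y$ is
\[
\exp\Big(-\int_x^y\int_{\bR\setminus[x,y]}\frac{\beta(v)}{(v-u)^2}\,\ud v\,\ud u\Big).
\]
\end{lemma}

\begin{proof}
The event in question is the event $\sE$ that the $0$-line from $x$ reaches $y$ without touching another site. Until it hits the boundary, this line is $\SLE_4$ with partition function $\sU_\beta=\prod_{i<j}|x_i-x_j|^{d_id_j/2}$. Let $\beta^*$ equal $1$ on $(x,y)$ and $-\beta$ elsewhere. Summation by parts shows that $\sU_{\beta^*}/\sU_\beta$ is the displayed quantity.

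Let $Q_t\in(0,1]$ be this ratio for the data transported by the Loewner map at time $t$. The jumps of $\beta$ and $\beta^*$ have equal squares. Hence $Q_t$ is a martingale, and weighting by $Q_t/Q_0$ gives the law of the line for $\beta^*$, up to its first boundary hit \cite{SW05}. On $\sE$ we have $Q_t\to1$, because the image of $(x,y)$ shrinks to a point away from the images of the other sites. By \ref{L2}, $\PR_{\beta^*}[\sE]=1$. Since $Q$ is bounded, we get $1=\PR_\beta[\sE]/Q_0$.
\end{proof}

By conformal invariance and symmetry, the lemma applies to any two consecutive point sites when the data takes values in $[m,m+1]$.

\subsection{Changing the data on one site}

\begin{lemma}\label{lem:one}
Suppose that $\beta$ has no junctions, and let $J$ be the support of an interval site of level $m$. Let $\beta^\nu$ be piecewise constant, equal to $\beta$ off $J$, with values in $\{m,m+1\}$ on $J$, and such that $\beta^\nu\to\beta$ weakly-$*$. Count $J$ as one site also for $\beta^\nu$. Then the law of $\vartheta$ under $\PR_{\beta^\nu}$ converges in total variation to its law under $\PR_\beta$.
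\end{lemma}

\begin{proof}
\emph{Step 1: a stopped exploration.} Let $\delta>0$ be so small that the closed $\delta$-neighborhood $K$ of $J$ meets no other support. We build an exploration $A_\delta$ by one rule for $\beta$ and all $\beta^\nu$. As long as a component outside the pockets carries a piece of an original site other than $J$, choose such a piece. Start a line at its first point, aimed at a point just before it. Stop the line when it terminates, hits another site, or hits $K$. Abort the procedure if it needs more than $1/\delta$ lines.

Each line either uses up its piece, ends with a new crossing, or ends with an arc reaching $K$. In the last two cases the number of pieces increases by at most one.

Let $\sG$ be the event that the procedure is not aborted and that all remaining tips have level $m$. On $\sG$, the only non-flat component outside the pockets is the one adjacent to $J$, denoted $O$. It carries $J$ and some number $\ell$ of tips, and its data lies in $[m,m+1]$. Let $\vartheta_\delta$ be the pattern obtained from $A_\delta$ by extending every tip to $J$; off $\sG$, define it arbitrarily.

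Complete the exploration. On $\sG$, we have $\vartheta=\vartheta_\delta$ unless two tips become joined to each other. In that case, by planarity, two tips that are consecutive sites of $O$ become joined. Let $N$ be the number of such consecutive pairs. On $\sG$, put
\[
H=\EX_\beta[N\mid A_\delta],\qquad H_\nu=\EX_{\beta^\nu}[N\mid A_\delta].
\]

\emph{Step 2: the limit $\delta\to0$ under $\PR_\beta$.} Fix a complete exploration $A^*$ of the same field. Let $\sE_\delta$ be the event that $K$ meets no pocket of $A^*$ at a site other than $J$, and no crossing without an end on $J$. By continuity of the lines, these sets stay at positive distance from $J$. Hence $\PR_\beta[\sE_\delta]\to1$.

As in Lemma~\ref{lem:crossings}, every arc of $A_\delta$ lies in a crossing or a pocket of $A^*$. On $\sE_\delta$, an arc that reaches $K$ is therefore part of a crossing with one end on $J$, and begins at its other end. Different arcs give different crossings. So on $\sE_\delta$ the procedure needs at most $n+2|\vartheta|$ lines, all tips have level $m$, and we have $\ell\le|\vartheta|$ and $N=0$.

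It follows that $\PR_\beta[\sG]\to1$ and that $\ell$ is tight. Moreover, $H\le\ell\,\PR_\beta[\sE_\delta^c\mid A_\delta]$ tends to zero in probability. Thus
\[
\varepsilon(\delta)\coloneqq\PR_\beta[\sG^c]+\EX_\beta[\mathbf 1_\sG\min(1,H)]\longrightarrow0,\qquad\text{and}\qquad\PR_\beta[\vartheta\ne\vartheta_\delta]\le\varepsilon(\delta).
\]

\emph{Step 3: the limit $\nu\to\infty$ for fixed $\delta$.} The harmonic extension of $\beta^\nu-\beta$ vanishes on $\bT\setminus J$. It tends to zero with its derivatives, uniformly at positive distance from $J$. Multiply it by a smooth cutoff that vanishes near $J$ and equals $1$ at distance at least $\delta/2$ from $J$. The result tends to zero in Dirichlet norm. By the Cameron--Martin theorem and \ref{L5}, the law of $A_\delta$ under $\PR_{\beta^\nu}$ converges in total variation to its law under $\PR_\beta$. So does the law of $\vartheta_\delta$.

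For each realization of $A_\delta$ in $\sG$, Lemma~\ref{lem:two} computes $H_\nu$ and $H$. A uniformizing map of $O$ is analytic near $J$, and the images of the tips are away from the image of $J$. So the data on $J$ enters only through integrals against fixed continuous functions, and $H_\nu\to H$. Therefore
\[
\limsup_{\nu\to\infty}\PR_{\beta^\nu}[\vartheta\ne\vartheta_\delta]\le\lim_{\nu\to\infty}\Big(\PR_{\beta^\nu}[\sG^c]+\EX_{\beta^\nu}[\mathbf 1_\sG\min(1,H_\nu)]\Big)=\varepsilon(\delta).
\]
The upper limit of the distance between the two laws of $\vartheta$ is thus at most $2\varepsilon(\delta)$. Let $\delta\to0$.
\end{proof}

\subsection{Continuity in the boundary data and the general formula (Theorem~\ref{thm:main})}

\begin{theorem}\label{thm:stable}
For any piecewise constant $\beta$, the law of $\vartheta$ under $\PR_\beta$ is the measure $\pi$ of Proposition~\ref{prop:limit}. If deformations $\beta^\nu$ converge to $\beta$, then the law of $\vartheta$ under $\PR_{\beta^\nu}$ converges to it in total variation.
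\end{theorem}

\begin{proof}
Fix $\varepsilon>0$. Proposition~\ref{prop:limit} holds for every sequence of staircases converging to $\beta$. So there is an open ball $\mathcal B$ around $\beta$ such that the law of $\vartheta$ is within $\varepsilon$ of $\pi$ for every staircase in $\mathcal B$.

The same holds for every deformation $\beta'\in\mathcal B$, by induction on the number of its interval sites. Indeed, approximate $\beta'$ on one interval site as in Lemma~\ref{lem:one}. The approximations are deformations with the same arcs $I'_i$, and they eventually lie in $\mathcal B$. They have one interval site fewer, and their laws converge to that for $\beta'$.

Finally, under $\PR_\beta$, draw a line from the first point of each site, and stop it at distance $r$ from its starting point. Map the component containing $0$ onto $\bD$, fixing $0$ with positive derivative. The resulting data $\beta'$ is a deformation of $\beta$. Its arc $I'_i$ runs from the $i$th tip to the last point of site $i$, or is the tip alone for a point site.

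All the lines lie within distance $r$ of the jump points. As $r\to0$, the conformal map therefore tends to the identity away from these points, uniformly over realizations. So $\beta'\in\mathcal B$ almost surely when $r$ is small. By \ref{L1} and Lemma~\ref{lem:crossings}, the conditional law of $\vartheta$ given the short lines is its law under $\PR_{\beta'}$. Averaging, we see that the law of $\vartheta$ under $\PR_\beta$ is within $\varepsilon$ of $\pi$. As $\varepsilon$ was arbitrary, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:stable} and Proposition~\ref{prop:limit} give \eqref{eq:main}, the absolute convergence and the tail bound.

Suppose that $0\le\beta\le1$. Then all sites have level $0$, and there are no junctions. The marks of any pattern alternate around the circle, so every pattern is admissible. A matrix with unit diagonal and rank at most two has the form $([f_i,g_j])$ for a point of $\sV$. Multiply \eqref{eq:main} by $\Delta_\alpha$ and sum over $\alpha$. The bounds of Lemma~\ref{lem:straight} and Proposition~\ref{prop:limit} allow us to exchange the sums, which gives \eqref{eq:genfun}.
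\end{proof}

\subsection{Quadrilaterals (Theorem~\ref{thm:quad})}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
The completed graph of $\beta$ passes through height $0$ at each $x_j$. Let the block $E_j$ consist of the sites between the passages at $x_j$ and $x_{j+1}$. If some crossing joins $E_1$ to $E_3$, then the first such crossing has level $0$, since all earlier ends in $E_1$ are paired among themselves. By Proposition~\ref{prop:frontier}, $\sC_+$ is thus the event that some crossing joins $E_1$ to $E_3$. Likewise, $\sC_-$ is the event that some crossing joins $E_2$ to $E_4$.

Take staircases $\beta^\nu\to\beta$, and let $t=e^{2\pi\ii s}$. Attach $f_j$ to all up-steps and $g_j$ to all down-steps in the block $E_j$, where
\[
f_1=(1,0),\quad g_1=g_2=(0,1),\quad f_2=f_3=(1,1),\quad g_3=g_4=(t-1,t),\quad f_4=(1/t,0).
\]
Then $[f_j,g_j]=1$, $W_{12}=W_{23}=W_{34}=1$, and $W_{41}=1/t$. Let $T_\nu(s)$ be the resulting value of \eqref{eq:cauchy}. It is a Laurent polynomial in $t$.

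The proof of Proposition~\ref{prop:limit} applies with the four blocks in place of the sites. The rising clusters are $\{E_4,E_1\}$ and $\{E_2,E_3\}$, and the falling clusters are $\{E_1,E_2\}$ and $\{E_3,E_4\}$. We have $\kappa_j=1$ and $h_0=0$, and Step~1 is valid for every $s\in\bC$. The sign condition in Step~2 holds because $\beta^\nu\ge0$ on $E_1,E_3$ and $\beta^\nu\le0$ on $E_2,E_4$. Hence $T_\nu\to T$ locally uniformly, and $|\hat T_\nu(l)|\le Ce^{-cl^2}$. In particular, $T$ is entire and has period $1$.

Consider a matching $\omega$ for which $[\omega]$ is not identically zero. Its links inside a block join opposite steps. It has no link between adjacent blocks. Indeed, the innermost link between $E_1$ and $E_2$ would join a step from $1$ to $0$ with a step from $0$ to $-1$, and contribute $[g_1,g_2]=0$. The other three adjacent pairs are treated in the same way. By planarity, exactly one of the following cases occurs.
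\begin{itemize}[leftmargin=*]
\item All links lie inside the blocks. Then $[\omega]=1$.
\item Some links join $E_1$ to $E_3$. The possible brackets are $[f_1,g_3]=t$, $[f_3,g_1]=1$, $[f_1,f_3]=1$ and $[g_1,g_3]=1-t$. The first such link leaves $E_1$ at a step from $0$ to $1$ and reaches $E_3$ at a step from $1$ to $0$. It contributes $t$, so $[\omega]\in t\,\bZ[t]$.
\item Some links join $E_2$ to $E_4$. The possible brackets are $[f_2,g_4]=1$, $[f_4,g_2]=1/t$, $[f_2,f_4]=-1/t$ and $[g_2,g_4]=1-t$. The last two occur equally often, because each block has as many up-steps as down-steps. The first such link contributes $[f_4,g_2]$, so $[\omega]\in t^{-1}\bZ[t^{-1}]$.
\end{itemize}
At $t=1$ we have $[\omega]=1$ for every compatible $\omega$. For an incompatible $\omega$ we have $[\omega]=0$ at $t=1$, because it links two down-steps. By Lemma~\ref{lem:cauchy}, the probabilities of the three cases under $\PR_{\beta^\nu}$ are therefore $\hat T_\nu(0)$, $\sum_{l\ge1}\hat T_\nu(l)$ and $\sum_{l\le-1}\hat T_\nu(l)$. Let $\nu\to\infty$ and apply Theorem~\ref{thm:stable}.
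\end{proof}

\end{document}
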